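\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\hth}{\widehat\vartheta}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}

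\begin{document}

\title{A converse theorem for indefinite theta series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theta series of cones with time-like rational walls are mock modular forms of higher depth, whose iterated shadows are unary theta series. In depth one, the converse is classical. We determine in every depth which such mock modular forms are quotients of indefinite theta series. The obstructions are Massey products of a holomorphic anomaly equation, and only those of order at most five matter, however large the depth. This rests on a vanishing theorem for the homology of rational orthogonal groups, proved by means of the theta correspondence. As an application, we find mock theta functions of depth three which pass all tests of depth two, but are transcendental over the ring of indefinite theta series.
\end{abstract}

\maketitle

\section{Introduction}

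Zwegers \cite{Zw} explained Ramanujan's mock theta functions by means of theta series of signature $(1,n-1)$, which he completed to modular forms using the error function. Alexandrov, Banerjee, Manschot and Pioline \cite{ABMP} introduced generalized error functions and treated signature $(2,n-2)$. Their construction was extended to every signature by Nazaroglu \cite{Na}, and further cones were treated by Westerholt-Raum \cite{WR} and by Funke and Kudla \cite{FK}. The resulting series are mock modular forms of higher depth in the sense of Zagier and Zwegers (see \cite{GMN}), and their iterated shadows are unary theta series. We call any form with this property a mock theta function.

In this work we ask which mock theta functions arise in this way, up to multiplication and division by modular forms. To a mock theta function we attach words, whose letters record its successive shadows. They are generated by a triangular system $D\mathbf f=A\mathbf f$, the holomorphic anomaly equation. Our main result, Theorem \ref{main}, states that in every depth the following properties of $f$ are equivalent:
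\begin{itemize}
\item $f$ is a quotient of indefinite theta series, or merely algebraic over such series;
\item $f$ is a quotient of theta series of cubes, of the type proposed in \cite[\S6]{ABMP};
\item the words of $f$ are combinations of the words of simplicial cones;
\item $f$ solves an anomaly equation whose Massey products vanish up to order five.
\end{itemize}
There is a priori one obstruction for each order up to the depth. The one of order $k$ lies in the groups $H_{k-2}(O(V),\cS(V))$, where $V$ runs over positive definite rational quadratic spaces of dimension $k$ and $\cS(V)$ is a space of Schwartz functions twisted by the determinant. We prove that these groups vanish for $k\geq6$, and that for $k\geq 7$ the homology vanishes in all degrees. In contrast, the obstructions of orders two and three do occur. Thus the classical converse theorem fails in higher depth, and it cannot be repaired by conditions on pairs of consecutive shadows.

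\subsection{Mock theta functions and anomaly equations}

In depth one, every unary theta series is the shadow of a quotient of indefinite theta series \cite{Zw,Za}. In higher depth, the non-holomorphic part of a theta series is a sum of iterated Eichler integrals, one for each ordering of the walls \cite{Ma,BKMN}. These sums are our words of cones. We know of no earlier converse theorem for these $q$-series in arbitrary depth.

The question matters because a mock modular form is often given only through its anomaly. This is the case for the generating series of D4-D2-D0 indices, whose anomaly equation was derived from S-duality by Alexandrov and Pioline \cite{AP}. For threefolds with one K\"ahler modulus, Alexandrov and Bendriss \cite{AB} solved it by theta series on an enlarged lattice, and we borrow from them the idea of enlarging the lattice. Another source of forms of depth two is the coupling of Eisenstein series \cite{BN}. Our theorem describes when an anomaly equation has solutions in theta series. It does not prove that the geometric series satisfy the equation predicted by S-duality, a problem raised again in \cite{AFKPS}.

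\subsection{Scissors congruence and the theta correspondence}

The words of a cone are analogous to the iterated Dehn invariants of a spherical polytope. The passage from such invariants to the homology of orthogonal groups through the Tits building is a standard method in scissors congruence \cite{Du,Go}. Its formulation by a bar complex is in the spirit of \cite{MNP}, and the Massey products are those of May \cite{May}. Here the coefficients are Schwartz functions, which ties the problem to the homological theta correspondence of \cite{APS}. The vanishing for $k\geq6$ uses Arthur's classification \cite{Ar}, through statement (A) of \S\ref{sec_input}, and so shares its reliance on the twisted weighted fundamental lemma. Only the bound five depends on this input.

\subsection{Outline}

In \S\ref{sec_mock} we define mock theta functions and their anomaly equations. In \S\ref{sec_theta} we compute the words of an indefinite theta series and construct series with prescribed words. In \S\ref{sec_conv} we deduce the converse theorem from the homological results of \S\ref{sec_hom}. In \S\ref{sec_app} we construct the examples of depth two and three.

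\section{Mock theta functions and their anomaly equations}\label{sec_mock}

In this section we show that the iterated shadows of a mock theta function are well defined.

Quadratic spaces are non-degenerate and defined over $\IQ$, with bilinear form $B$ and $Q(x)=B(x,x)$. As in \cite{ABMP}, time-like vectors have positive norm. We let $S(V)$ be the space of functions $V\to\IC$ which are supported on a lattice and periodic under a lattice. This is the Schwartz space of $V\otimes\IA_f$, where $\IA_f$ is the ring of finite adeles. With $\IC[V]$ the ring of polynomial functions, we put $\cX(V)=\IC[V]\otimes S(V)$. Then $\cX(V_1\oplus V_2)=\cX(V_1)\otimes\cX(V_2)$. Modular forms have integral or half-integral weight and arbitrary congruence level.

\subsection{Mock theta functions}

For $\tau=\tau_1+\I\tau_2\in\IH$ we write $q=e^{2\pi\I\tau}$ and
\[
s=\frac1{8\pi\tau_2},\qquad L=16\pi\I\,\tau_2^2\,\partial_{\bar\tau},\qquad G_s(u)=\frac{e^{-u^2/4s}}{\sqrt{4\pi s}} .
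\]
The operator $L$ lowers the weight by two, and $Ls=1$. Let $\ell$ be a positive definite line, oriented by a unit vector $e\in\ell\otimes\IR$, and let $u=B(e,x)$. For $\varphi\in S(\ell)$ we set
\[
t_0[\varphi]=\sum_{x\in\ell}\varphi(x)\,G_s'(u)\,q^{-u^2/2},\qquad
t_1[\varphi]=\sum_{x\in\ell}\varphi(x)\,G_s(u)\,q^{-u^2/2}.
\]
They depend on the odd and the even part of $\varphi$, respectively. They have the form $\tau_2^\kappa\,\theta(-\bar\tau)$, where $\theta$ is a unary theta series of weight $\kappa=\frac32$ or $\frac12$. Let $\cT$ be the span of these functions and of the constant $1$, for which $\kappa=0$.

\begin{definition}
A function $f$ is \emph{admissible} if, for some holomorphic modular form $g\neq0$, the product $gf$ is real-analytic on $\IH$, transforms like a modular form, and has polynomial growth at the cusps. Let $\cF_{-1}=0$, and let $\cF_r$ be the span of the admissible $f$ such that $Lf\in\cT\cdot\cF_{r-1}$. The elements of $\cF=\bigcup_r\cF_r$ are the (completed) \emph{mock theta functions}.
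\end{definition}

The space $\cF$ is an integral domain, graded by the weight.

\begin{proposition}\label{indep}
Mock theta functions have the following properties.
\begin{enumerate}
\item[i)] Each $f\in\cF$ is the restriction to $w=-\bar\tau$ of a function $f(\tau,w)$ on $\IH^2$, meromorphic in $\tau$ and holomorphic in $w$. For $\tau$ outside a discrete set, $f(\tau,\cdot)$ extends continuously to $\IR$ and has a limit $f^+(\tau)$ as $w\to\I\infty$ in vertical strips.
\item[ii)] The multiplication map $\cT\otimes\cF\to\cT\cdot\cF$ is injective.
\item[iii)] A mock theta function of given weight is determined by its holomorphic part $f^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) We use induction on $r$. The equation for $Lf$ takes the form
\[
\partial_wf=\sum_i(\tau+w)^{\kappa_i-2}\,\theta_i(w)\,f_i(\tau,w).
\]
The right side can be integrated from $\I\infty$, because $\theta_i$ is cuspidal when $\kappa_i=\frac32$. The integral is continuous up to $\IR$, because $\theta_i(w)=O(1+(\operatorname{Im}w)^{-3/4})$. On $w=-\bar\tau$ it differs from $f$ by a meromorphic function of $\tau$.

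ii) Suppose that $\sum_i(\tau+w)^{\kappa_i}\theta_i(w)f_i(\tau,w)=0$, with linearly independent $\theta_i$ and non-zero $f_i$. Let $\kappa$ be the largest $\kappa_i$. For $x\in\IQ$, choose a parabolic element $\gamma$ fixing $x$ in a group for which all the $\theta_i$ are modular. Replace $w$ by $\gamma^nw$, divide by the automorphy factor of weight $\kappa$, and let $n\to\infty$. Since $\gamma^nw\to x$, part i) gives
\[
\sum_{\kappa_i=\kappa}\theta_i(w)\,f_i(\tau,x)=0\qquad\text{for all }w .
\]
So these $f_i(\tau,\cdot)$ vanish on $\IQ$, hence on $\IR$. By the reflection principle they vanish identically, which is a contradiction.

iii) Letting $w\to\I\infty$ in the transformation law shows that $f(\gamma\tau,-\gamma\infty)$ is a multiple of $f^+(\tau)$, for $\gamma$ in the group of $f$. If $f^+=0$, then for $\tau$ outside a countable set $f(\tau,\cdot)$ vanishes on a dense subset of $\IR$. We conclude as in ii).
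\end{proof}

\subsection{Letters}

\begin{definition}
The space $\cA$ of \emph{letters} is spanned by symbols $[e;\xi]$, where $(\ell,e)$ is an oriented positive line and $\xi\in\cX(\ell)$. They are linear in $\xi$, invariant under isometries, and satisfy $[-e;\xi]=-[e;\xi]$.
\end{definition}

Thus $\cA$ is the direct sum, over isometry classes of lines, of the odd parts of $\cX(\ell)$. Fix one oriented line in each class, and a basis of $S(\ell)$ made of even and odd functions $\varphi$. The corresponding non-zero $t_0[\varphi]$ and $t_1[\varphi]$, together with $1$, form a basis of $\cT$, because different classes give exponents in different square classes. By Proposition \ref{indep} ii), the formula
\[
Lf=Ef+\sum_{\varphi\text{ odd}}t_0[\varphi]\,D_{0,\varphi}f+\sum_{\varphi\text{ even}}t_1[\varphi]\,D_{1,\varphi}f
\]
defines derivations $E$, $D_{0,\varphi}$ and $D_{1,\varphi}$ of $\cF$, which map $\cF_r$ to $\cF_{r-1}$. We put
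\begin{equation}\label{defD}
D_{a+2,\varphi}=D_{a,\varphi}E-ED_{a,\varphi},\qquad
Df=\sum_{a,\varphi}\Bigl[e;\frac{u^a}{a!}\,\varphi\Bigr]\otimes D_{a,\varphi}f\ \in\ \cA\otimes\cF .
\end{equation}
The sum is finite. Applying $D$ repeatedly to the last factor gives maps $D^k:\cF\to\cA^{\otimes k}\otimes\cF$. The \emph{depth} of $f$ is the largest $k$ with $D^kf\neq0$.

Let $\cM$ be the ring generated by the meromorphic modular forms and by the non-holomorphic Eisenstein series of weight two. If $Df=0$, then $L^jf=E^jf$ for all $j$, and this vanishes for large $j$. Since $L$ maps that Eisenstein series to a non-zero constant, it follows that $\ker D=\cM$. In particular, $D$ is $\cM$-linear.

The iterated derivatives of $f$ span a finite-dimensional space. Therefore $f$ is a component of a vector $\mathbf f\in\cF^m$ satisfying
\begin{equation}\label{anomaly}
D\mathbf f=A\,\mathbf f ,
\end{equation}
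where $A$ is a strictly triangular matrix of letters. We call \eqref{anomaly} an \emph{anomaly equation}, and we say that $f$ solves it if $f$ is a $\IC$-linear combination of the components of such a vector.

\section{Theta series of polyhedral cones}\label{sec_theta}

In this section we compute $D^k$ on indefinite theta series. We then construct a series with any given simplicial cone as its top word.

\subsection{Modular completion}

\begin{definition}
A \emph{kernel} on a quadratic space $W$ is a linear combination $\Phi$ of functions
\begin{equation}\label{term}
P(x)\,\sign B(C_1,x)\cdots\sign B(C_r,x),
\end{equation}
considered away from their walls. Here $P\in\IC[W]$, and $C_1,\dots,C_r\in W$ form a basis of a positive definite subspace $U$. The kernel is \emph{convergent} if it vanishes wherever $Q(x)+c|x|^2>0$, for some $c>0$ and some Euclidean norm $|\cdot|$.
\end{definition}

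Let $\Delta=B^{-1}(\partial_x,\partial_x)$. We define $\Phi_s=e^{s\Delta}\Phi$ on each term \eqref{term}, by convolution with the heat kernel along $U$ and by the terminating exponential series along $U^\perp$. For $P=1$ and $s=1/4\pi$, this is the generalized error function $E_r(\{C_i\};x)$ of \cite{ABMP}. For $\Phi$ convergent and $\varphi\in S(W)$, we set
\[
\hth[\Phi,\varphi]=\sum_{x\in W}\varphi(x)\,\Phi_s(x)\,q^{-Q(x)/2}.
\]
For a wall with unit normal $e$, write $x=ue+y$ with $y\in e^\perp$, and let $J_a\Phi(y)$ be the jump of $\partial_u^a\Phi$ across $u=0$. The symbol $\Delta\Phi$ denotes the Laplacian taken away from the walls. If $\Phi$ is a convergent kernel, then so are $\Delta\Phi$ on $W$ and $J_a\Phi$ on $e^\perp$.

The next proposition is the construction of \cite{ABMP,Na}, in the form we need.

\begin{proposition}\label{completion}
Let $\Phi$ be a convergent kernel.
\begin{enumerate}
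\item[i)] The series $\hth[\Phi,\varphi]$ converges and lies in $\cF$. Its holomorphic part is $\sum_x\varphi(x)\Phi(x)q^{-Q(x)/2}$, where on the walls $\Phi(x)$ means $\lim_{s\to0}\Phi_s(x)$.
\item[ii)] For each wall, write $\varphi=\sum_i\varphi_i'\otimes\varphi_i''$ along the normal line and the wall. Then
\begin{equation}\label{Dtheta}
D\hth[\Phi,\varphi]=\sum_{\rm walls}\ \sum_{a,i}\Bigl[e;\frac{u^a}{a!}\,\varphi_i'\Bigr]\otimes\hth[J_a\Phi,\varphi_i''] .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By Green's formula on each chamber, the Laplacian of $\Phi$ as a distribution is $\Delta\Phi+\sum_{\rm walls}(\delta'(u)J_0\Phi+\delta(u)J_1\Phi)$. Hence
\begin{equation}\label{heat}
\partial_s\Phi_s(x)=(\Delta\Phi)_s(x)+\sum_{\rm walls}\bigl(G_s'(u)\,(J_0\Phi)_s(y)+G_s(u)\,(J_1\Phi)_s(y)\bigr).
\end{equation}
We argue by induction on $\dim W$ and on the degree of the polynomials. Integrating \eqref{heat} from $0$, for $x$ off the walls, shows that $\Phi_s$ depends only on $\Phi$. We claim that it also gives, for $0<s\leq s_0$ and some $c>0$,
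\begin{equation}\label{bound}
|\Phi_s(x)|\leq C(1+|x|)^N\exp\Bigl(-\frac{(Q(x)+c|x|^2)_+}{8s}\Bigr),
\end{equation}
where $z_+=\max(z,0)$. The initial value $\Phi$ and the first term of \eqref{heat} obey this bound. For the wall terms, split $e^{-u^2/4s}=e^{-u^2/16s}e^{-3u^2/16s}$. The integral $\int_0^{s_0}s^{-1/2}(1+|u|/s)e^{-u^2/16s}\,\de s$ is bounded in $u$, while
\[
\tfrac32u^2+(Q(y)+c|y|^2)_+\geq(Q(x)+c'|x|^2)_+
\]
for small $c'>0$. This proves \eqref{bound}, which extends to the walls by continuity.

So $F=\Phi_{1/4\pi}\,e^{\pi Q/2}$ has Gaussian decay. Its derivatives are $O(e^{C|x|^2})$, with $C$ independent of their order. Interpolation inequalities on unit balls then show that $F$ is a Schwartz function. We may assume $\Phi$ homogeneous of degree $\lambda$. Then $\Phi_{1/4\pi}$ satisfies $(\Delta+2\pi x\partial_x)\Phi_{1/4\pi}=2\pi\lambda\,\Phi_{1/4\pi}$. By Vign\'eras' theorem \cite{Vi}, \cite[\S2.1]{ABMP}, the series $\hth[\Phi,\varphi]$ is a combination of components of a form of weight $\lambda+\frac12\dim W$ for a Weil representation. These components are bounded at $\I\infty$ by \eqref{bound}, so the series is admissible.

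Equation \eqref{heat} now gives
\[
L\hth[\Phi,\varphi]=\hth[\Delta\Phi,\varphi]+\sum_{\rm walls}\sum_i\sum_{\nu=0,1}t_\nu[\varphi_i']\,\hth[J_\nu\Phi,\varphi_i''] .
\]
Thus $\hth[\Phi,\varphi]\in\cF$. The holomorphic part is the limit $s\to0$ at fixed $q$, which by \eqref{bound} may be taken termwise. Finally, the commutator of $J_a$ with the Laplacian is $J_{a+2}$. Comparison with \eqref{defD} proves ii).
\end{proof}

\begin{definition}
A \emph{theta quotient} is an $\cM$-linear combination of series $\hth[\Phi,\varphi]$, for spaces $W$ of any signature. We denote the set of theta quotients by $\Theta$.
\end{definition}

Taking orthogonal sums shows that $\Theta$ is a subring of $\cF$. By \eqref{Dtheta}, it is stable under all $D_{a,\varphi}$.

\subsection{The words of a cone}

Let $V$ be positive definite of dimension $k$. Gram--Schmidt orthogonalization turns an ordered basis $C_1,\dots,C_k$ of $V$ into oriented rational lines $(\ell_i,e_i)$. For $\xi=\sum\xi_1\otimes\dots\otimes\xi_k$ in $\cX(V)=\bigotimes_i\cX(\ell_i)$, we put
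\[
[C_1,\dots,C_k;\xi]=\sum[e_1;\xi_1]\otimes\dots\otimes[e_k;\xi_k].
\]

\begin{definition}
The space $\cP_k\subset\cA^{\otimes k}$ is spanned by the \emph{words of cones}
\[
\sigma(C;\xi)=\sum_{\pi\in\mathfrak S_k}[C_{\pi(1)},\dots,C_{\pi(k)};\xi],
\]
for all $V$, all bases $C$ of $V$ and all $\xi\in\cX(V)$. In particular $\cP_1=\cA$.
\end{definition}

\begin{proposition}\label{necessary}
For all $k\geq1$ we have $D^k\Theta\subset\cP_k\otimes\cF$.
\end{proposition}

\begin{proof}
Iterate \eqref{Dtheta}. The result is a sum over $k$-tuples of orthogonal lines, each spanning a positive subspace $V\subset W$. Each tuple contributes through the iterated jump of $\Phi$, which lies in $\IC[V]\otimes\{\text{convergent kernels on }V^\perp\}$.

For a single term \eqref{term}, the tuples which contribute are the Gram--Schmidt lines of the ordered $k$-element subsets $I$ of the $C_i$. The jump is then $2^kP(x)\prod_{j\notin I}\sign B(C_j,y)$, with $y$ the component of $x$ in $V^\perp$. It does not depend on the ordering of $I$. It need not be convergent, so we apply to every term a fixed linear projection from the kernels on $V^\perp$ onto the convergent ones. This leaves the total unchanged. The sum over the orderings of $I$ now produces words of cones.
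\end{proof}

\subsection{Cubes with prescribed word}\label{sec_cubes}

We call $\hth[\Phi,\varphi]$ \emph{cubical} if $\Phi$ is a polynomial times $\prod_{j=1}^{n_+}(\sign B(C_j,x)-\sign B(C_j',x))$, where $(n_+,n_-)$ is the signature. Such a series has $2^{n_+}$ vertices. We use reflections to cancel the contributions of all but one.

Let $V$ and $C_1,\dots,C_k$ be as above, and let $P\in\IC[V]$ and $\varphi\in S(V)$. Choose an even lattice $\Lambda_0\subset V$ such that $\varphi$ is a function on $\Lambda_0^*/\Lambda_0$. Let $C_j^\star$ be the dual basis. Choose an integer $t>0$ such that all $tC_j^\star$ lie in $\Lambda_0$ and the even matrix $2\delta_{ij}-t^2B(C_i^\star,C_j^\star)$ is negative definite. By \cite[\S1.12]{Ni}, this is the Gram matrix of vectors $v_1,\dots,v_k$ in some negative definite even unimodular lattice $\Lambda$. In $W=V\oplus\Lambda_\IQ$, put $C_j'=tC_j^\star+v_j$, so that
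\[
B(C_i',C_j')=2\delta_{ij},\qquad B(C_i,C_j')=t\,\delta_{ij}.
\]
The reflection $r_j$ in the root $C_j'$ acts trivially on the discriminant group of $\Lambda_0\oplus\Lambda$. Hence it preserves $\varphi\otimes1_\Lambda$. The $v_j$ are linearly independent, so there is a linear projection $W\to V$ which kills every $C_j'$. Let $\tilde P$ be the pull-back of $P$ under it. Then
\[
\xi=\tilde P\cdot(\varphi\otimes1_\Lambda)\in\cX(W)
\]
is invariant under all $r_j$.

For $I\subset\{1,\dots,k\}$, let $V_I$ be the span of the $C_i$ with $i\in I$, and let $W^I$ be its orthogonal complement in $W$. Let $M_I\subset\cX(W^I)$ be the smallest subspace such that $\xi\in\cX(V_I)\otimes M_I$. It has finite dimension. For $I\subset J$, put $V_{IJ}=V_J\cap V_I^\perp$. Then $M_I\subset\cX(V_{IJ})\otimes M_J$. In bases of the $M_I$, these inclusions are matrices $\xi_{IJ}$ with entries in $\cX(V_{IJ})$, and
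\begin{equation}\label{compose}
\xi_{IK}\,\xi_{KJ}=\xi_{IJ}\qquad(I\subset K\subset J).
\end{equation}
On $W^I$, consider the kernel
\[
\Phi^I(x)=\prod_{j\notin I}\tfrac12\bigl(\sign B(C_j,x)-\sign B(C_j',x)\bigr).
\]
To $\eta=\sum P'\varphi'\in M_I$ we attach the series $\sum\hth[P'\Phi^I,\varphi']$. Let $\mathbf f_I$ be the vector of these series, for $\eta$ running over the basis of $M_I$. We take $\xi$ as the basis of $M_\emptyset$.

\begin{proposition}\label{cubes}
The kernels $\Phi^I$ are convergent, and the following holds.
\begin{enumerate}
\item[i)] For $J=I\cup\{j\}$, let $e_{IJ}$ be the unit vector along the projection of $C_j$ to $V_{IJ}$. Then
\begin{equation}\label{cubeeq}
D\mathbf f_I=\sum_{j\notin I}[e_{IJ};\xi_{IJ}]\ \mathbf f_J .
\end{equation}
\item[ii)] Every element of $\cP_k\otimes\cM$ equals $D^kg$, for some $\cM$-linear combination $g$ of the cubical series $\mathbf f_\emptyset$.
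\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $B(C_j,x)B(C_j',x)\leq0$ for all $j$. Then $x$ is orthogonal to $k$ vectors $(1-a_j)C_j+a_jC_j'$ with $a_j\in[0,1]$. Their Gram matrix
\[
(1-a_i)(1-a_j)B(C_i,C_j)+2a_j\bigl(a_j+t(1-a_j)\bigr)\delta_{ij}
\]
is positive definite. As $W$ has $n_+=k$, we get $Q(x)<0$ unless $x=0$. These $x$ form a closed cone which contains the support of every $\Phi^I$. This proves convergence.

i) We apply \eqref{Dtheta}. For $j\notin I$, the reflection $r_j$ is trivial on $V_I$, so it fixes every element of $M_I$. These elements are therefore even along $C_j'$. Since a letter depends only on the odd part, the wall of $C_j'$ contributes nothing. The wall of $C_j$ contributes the stated term.

ii) Write $\tilde P=P+\sum_\alpha P_\alpha R_\alpha$, with $R_\alpha\in\IC[\Lambda_\IQ]$, $P_\alpha\in\IC[V]$ and $\deg P_\alpha<\deg P$. Iterating i) gives
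\[
D^k\mathbf f_\emptyset=\sigma(C;P\varphi)\otimes\hth[1,1_\Lambda]+\sum_\alpha\sigma(C;P_\alpha\varphi)\otimes\hth[R_\alpha,1_\Lambda].
\]
The series on $\Lambda$ lie in $\cM$. The first is a non-zero holomorphic modular form, so it is invertible in $\cM$. The claim follows by induction on $\deg P$.
\end{proof}

\section{The converse theorem}\label{sec_conv}

In this section we describe $\cP_k$ in terms of orthogonal groups, and prove the main result.

\subsection{The algebra of chains}

For $V$ positive definite, let $\cS(V)=\cX(V)\otimes\operatorname{or}(V)$, where $\operatorname{or}(V)$ is the orientation line. The group $O(V)$ of rational isometries acts on this line by the determinant. Let $\cG_k$ be the groupoid of positive definite forms on $\IQ^k$ and their isometries. Let $R_k$ be the normalized chain complex of its nerve, with coefficients in $\cS$. Then
\[
H_j(R_k)=\bigoplus_{\dim V=k}H_j(O(V),\cS(V)),
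\]
where $V$ runs over isometry classes. In particular, $R_1$ has homology $\cA$, concentrated in degree zero. Orthogonal sum is strictly associative on the $\cG_k$, so the shuffle product makes $R=\bigoplus_{k\geq1}R_k$ a differential graded algebra.

\begin{definition}
A square matrix $A$ of letters is \emph{unobstructed to order $N$} if there are matrices $X_1,\dots,X_N$, where the entries of $X_n$ are $(n-1)$-chains of $R_n$, such that $X_1$ represents $A$ and
\begin{equation}\label{MC}
\de X_n=\sum_{i=1}^{n-1}(-1)^iX_iX_{n-i}\qquad(2\leq n\leq N).
\end{equation}
\end{definition}

If \eqref{MC} holds below $n$, its right side is a cycle. Its class is a matrix over $H_{n-2}(R_n)$, the Massey product of order $n$. Thus the definition says that the Massey products of orders $2,\dots,N$ vanish for compatible choices.

Let $\operatorname{Bar}_k$ be the sum of the complexes $R_{k_1}\otimes\dots\otimes R_{k_m}$ with $\sum k_i=k$. We give $[x_1|\cdots|x_m]$ the degree $n_1+\dots+n_m$, where $n_i=\deg x_i+1$. Its differential is
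\[
\sum_i(-1)^{n_1+\dots+n_{i-1}}[\cdots|\de x_i|\cdots]-\sum_i(-1)^{n_1+\dots+n_i}[\cdots|x_ix_{i+1}|\cdots].
\]
The component $m=k$ of a chain of degree $k$ has a class in $H_0(R_1)^{\otimes k}=\cA^{\otimes k}$, which we call its \emph{leading word}.

\begin{proposition}\label{bar}
The homology of $\operatorname{Bar}_k$ vanishes below degree $k$. The leading words of its cycles of degree $k$ are exactly the elements of $\cP_k$.
\end{proposition}

\begin{proof}
Let $T_m(V)$ have as basis the ordered decompositions of $V$ into $m$ non-zero orthogonal subspaces. These correspond to flags in $V$. With the differential which merges adjacent summands, $T_*(V)$ is the shifted augmented chain complex of the Tits building. By the Solomon--Tits theorem (see \cite{Du}), its only homology is the Steinberg module $\St(V)\subset T_k(V)$. This module is spanned by the apartments $\sum_\pi\sign(\pi)F_\pi$, where $F_\pi$ is the flag of $C_{\pi(1)},\dots,C_{\pi(k)}$ and $C$ is a basis.

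Send $[x_1|\cdots|x_m]$ to the shuffle product of the $x_i$, labelled by the tautological decomposition and with the Koszul sign. This is a chain map from $\operatorname{Bar}_k$ to the chains of $\cG_k$ with coefficients in $T_*\otimes\cS$. The groupoid $\prod_i\cG_{k_i}$ is equivalent to that of spaces with a decomposition of type $(k_i)$. So the map is a quasi-isomorphism for each $m$, by the Eilenberg--Zilber theorem. Hence
\[
H_n(\operatorname{Bar}_k)=\bigoplus_{\dim V=k}H_{n-k}(O(V),\St(V)\otimes\cS(V)).
\]
For $n=k$, the leading word is induced by the inclusion $\St(V)\subset T_k(V)$. The Gram--Schmidt frame of $F_\pi$ has orientation $\sign(\pi)$ relative to $C$. So an apartment, tensored with $\xi$ and with the orientation of $C$, is sent to $\sigma(C;\xi)$.
\end{proof}

\subsection{Statement and proof}

\begin{theorem}\label{main}
For a mock theta function $f$ of any depth, the following are equivalent.
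\begin{enumerate}
\item[i)] $f$ is a theta quotient.
\item[ii)] $f$ is algebraic over the ring $\Theta$.
\item[iii)] $D^kf\in\cP_k\otimes\cF$ for all $k$.
\item[iv)] $f$ is an $\cM$-linear combination of $1$ and of the cubical series of \S\ref{sec_cubes}.
\item[v)] $f$ solves an anomaly equation whose matrix is unobstructed to order five.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications iv) $\Rightarrow$ i) $\Rightarrow$ ii) are clear, and i) $\Rightarrow$ iii) is Proposition \ref{necessary}.

iii) $\Rightarrow$ iv). If $f$ has depth $k\geq1$, then $D^kf\in\cP_k\otimes\cM$. Proposition \ref{cubes} ii) gives a combination $g$ of cubical series such that $f-g$ has smaller depth. By Proposition \ref{necessary}, $f-g$ again satisfies iii). We continue until we reach $\cM$.

ii) $\Rightarrow$ i). We use induction on the depth. For each derivation $\delta=D_{a,\varphi}$, the function $\delta f$ is algebraic over $\Theta$, so it lies in $\Theta$. Among the non-trivial relations $c_nf^n+\dots+c_0=0$ over $\Theta$ of least degree, choose one where $c_n$ has least depth. Applying $\delta$ gives a relation with leading coefficient $\delta c_n$, which must therefore be trivial. Its first two coefficients show that $c_n$ and $nc_nf+c_{n-1}$ lie in $\cM$. Thus $c_nf\in\Theta$ satisfies iii). Since $D$ is $\cM$-linear and $\cF$ is a domain, $f$ satisfies iii) as well, and so $f\in\Theta$.

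iv) $\Rightarrow$ v). Anomaly equations can be added as block sums, and their solutions can be multiplied by elements of $\cM$. So it suffices to show that the matrix of \eqref{cubeeq} is unobstructed. We prove this to every order.

Orient $V_I$ by the $C_i$ in increasing order. The induced orientations $o_{IJ}$ of $V_{IJ}$ satisfy $o_{IK}o_{KJ}=o_{IJ}$. For $J=I\cup\{j\}$, the orientation given by $e_{IJ}$ is $\epsilon_{IJ}o_{IJ}$, where $\epsilon_{IJ}=(-1)^{\#\{i\in I:\,i>j\}}$.

The bases of $V_{IJ}$ form a contractible groupoid, with one morphism between any two objects. We construct in it chains $c_{IJ}$ of degree $|J\setminus I|-1$ such that
\[
\de c_{IJ}=\sum_{I\subsetneq K\subsetneq J}(-1)^{|K\setminus I|}\,c_{IK}\,c_{KJ},
\]
where the product is induced by concatenation of bases. For $|J\setminus I|=1$, take any basis, with coefficient $\epsilon_{IJ}$. For $|J\setminus I|=2$, the right side is a sum of two objects with opposite coefficients, hence a boundary. For larger $|J\setminus I|$ it is a cycle of positive degree, hence again a boundary.

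A basis identifies $V_{IJ}$ with an object of $\cG_n$, where $n=|J\setminus I|$. Let $X_n$ be the matrix with blocks $c_{IJ}\otimes\xi_{IJ}\,o_{IJ}$ for $|J\setminus I|=n$. By \eqref{compose}, these matrices satisfy \eqref{MC}, and $X_1$ represents the matrix of \eqref{cubeeq}.

v) $\Rightarrow$ iii). By Theorem \ref{homology} below, $H_{n-2}(R_n)=0$ for all $n\geq6$. Therefore $X_1,\dots,X_5$ extend to a solution of \eqref{MC} for every $n$. Equation \eqref{MC} says that the entries of the matrix
\[
\sum_{n_1+\dots+n_m=k}[X_{n_1}|\cdots|X_{n_m}]
\]
are cycles of degree $k$ in $\operatorname{Bar}_k$. Their leading words are the entries of the matrix power $A^k$, formed in the tensor algebra of $\cA$. By Proposition \ref{bar}, these entries lie in $\cP_k$. Since $D^k\mathbf f=A^k\mathbf f$, we obtain iii).
\end{proof}

\begin{remark}
The proof shows that an anomaly equation which is unobstructed to order five is unobstructed to all orders, and that all its solutions in $\cF$ are theta quotients. No null vectors are needed to write them down.
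\end{remark}

\section{Homology of orthogonal groups}\label{sec_hom}

In this section we prove the following result, independently of what precedes.

\begin{theorem}\label{homology}
Let $V$ be positive definite of dimension $k$, and write $H_j=H_j(O(V),\cS(V))$.
\begin{enumerate}
\item[i)] If $k=2$, then $H_0\neq0$ and $H_j=0$ for $j>0$.
\item[ii)] If $k=3$, then $H_1\neq0$.
\item[iii)] If $k=6$, then $H_j=0$ unless $j\equiv2\bmod4$.
\item[iv)] If $k\geq7$, then $H_j=0$ for all $j$.
\end{enumerate}
The non-vanishing in i) and ii) already holds in polynomial degree zero.
\end{theorem}

\subsection{Reduction to local groups}

For a totally disconnected group, homology means the derived functor of coinvariants on smooth complex representations. It commutes with filtered colimits, and it vanishes in positive degrees for compact groups and for $p$-adic unipotent groups.

Let $\mathcal H_d$ be the space of harmonic polynomials of degree $d$. The module $\IC[V]\otimes\operatorname{or}(V)$ is a direct sum of modules $\mathcal H_d\otimes\det$. The group $O(V)$ is discrete and cocompact in $O(V\otimes\IA_f)$. The module induced from $\mathcal H_d\otimes\det$ is the direct sum of the finite parts of the automorphic representations $\pi$ with $\pi_\infty\cong\mathcal H_d\otimes\det$. Write $V_p=V\otimes\IQ_p$ and $G_p=O(V_p)$. By Shapiro's lemma and the K\"unneth formula, $H_*(O(V),\cS(V))$ is a direct sum of spaces
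\begin{equation}\label{kunneth}
H_*(\pi)=\varinjlim_\Sigma\ \bigotimes_{p\in\Sigma}H_*\bigl(G_p,S(V_p)\otimes\pi_p\bigr),
\end{equation}
for such $\pi$. Here $\Sigma$ runs over finite sets of primes, and the transition maps tensor with the classes in $H_0$ of the unramified vectors. The same holds for $SO(V)$.

We shall use two local facts. First, if $U\neq0$ is a quadratic space over $\IQ_p$, then
\begin{equation}\label{point}
\begin{split}
H_j(O(U),\IC)&=0\quad\text{for }j>0,\\
H_j(O(U),\det)&=\begin{cases}\IC&\text{if $U$ is a hyperbolic plane and $j=1$},\\0&\text{otherwise}.\end{cases}
\end{split}
\end{equation}
This is clear if $U$ is anisotropic. If $\dim U\geq3$, the image of the spin group is normal of finite index, and it acts on the Bruhat--Tits building with a chamber as fundamental domain. It therefore has the homology of a point. For the hyperbolic plane, $SO(U)=\IQ_p^\times$ has the homology of a circle, and a reflection acts by $-1$ on $H_1$.

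Second, let $M$ be a smooth $G_p$-module and let $n\leq2$. The group $H_j(G_p,S(V_p^n)\otimes M)$ is the space of compactly supported sections of a sheaf on the Gram matrices $T$. Its stalk at $T$ is $H_j(G_p,S(X_T)\otimes M)$, where $X_T\subset V_p^n$ is the fibre. By Witt's theorem, an orbit in $X_T$ is determined by the linear relations among the $n$ vectors. Stratifying by their rank and localizing in the same way \cite{BZ}, we get
\begin{equation}\label{orbit}
H_j(G_{p,x},M)=0\ \text{ for all }x\in X_T\quad\Longrightarrow\quad\text{the stalk at $T$ vanishes.}
\end{equation}
If the components of $x$ span a subspace of dimension $a$ whose radical has dimension $b$, then the stabilizer $G_{p,x}$ is an extension of an orthogonal group in $k-a-b$ variables by a unipotent group. In particular, it is unimodular.

\begin{proof}[Proof of Theorem \ref{homology} i) and ii)]
For $k=2$, the homology of $O(V)$ is a summand of that of $SO(V)$. For the latter group, $\pi$ is a character $\chi$. The group $SO(V_p)$ is compact or isomorphic to $\IQ_p^\times$. In the second case, the only possible higher homology is $H_1$, which is the space of invariants in $S(V_p)\otimes\chi_p$. An invariant has compact invariant support, so it is supported at the origin and vanishes. Thus $H_j=0$ for $j>0$. Integration over the orbit of a non-zero rational vector shows that $H_0(\chi)\neq0$ for every $\chi$. Choose $\chi$ trivial at infinity with $\chi^2\neq1$. A reflection exchanges $H_0(\chi)$ and $H_0(\chi^{-1})$, so it has the eigenvalue $-1$ on $H_0(SO(V),S(V))$. This proves i).

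For $k=3$, choose $p$ with $V_p$ isotropic, and take the automorphic character $\pi=\det_p\det_\infty$. There is a vector $x\in V_p$ whose orthogonal complement is a hyperbolic plane. The fibre through $x$ is one orbit, so by \eqref{point} the stalk of $H_1(G_p,S(V_p)\otimes\det)$ at $Q(x)$ is $\IC$. At every other prime, evaluation at $0$ shows that the characteristic function of a lattice has a non-zero class in $H_0$. So $H_1(\pi)\neq0$.
\end{proof}

\subsection{Results on the theta correspondence}\label{sec_input}

From now on $k\geq6$. The group $\Mp_2(\IQ_p)$ acts on $S(V_p)$ by the Weil representation $\omega$, which commutes with the linear action of $G_p$. Its representations $\rho$ are taken genuine exactly when $k$ is odd, so that $\SL_2(\IQ_p)$ acts on $S(V_p)\otimes\rho^\vee$. We write $\Theta_p(\rho)$ for the coinvariants. A \emph{sign character} is a product $\prod_{v\in T}\det_v$ over a finite set $T$ of places of even cardinality. We use the following results.

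\begin{enumerate}
\item[(A)] (\cite{Ar}, \cite[Thm.~2.1]{CZ1}, \cite{Is}.) For each automorphic $\pi$ there is a formal sum $\boxplus_i\,\phi_i\boxtimes S_{d_i}$, with $\phi_i$ unitary, cuspidal and self-dual on $GL(n_i)$ and $\sum n_id_i=2\lfloor k/2\rfloor$, with the following property. For almost all $p$, the Satake eigenvalues of $\pi_p$ are the numbers $\alpha p^j$, where $\alpha$ is an eigenvalue of $\phi_{i,p}$ and $j=\frac{d_i-1}2,\frac{d_i-3}2,\dots,\frac{1-d_i}2$.
\item[(B)] (\cite{JS}.) These eigenvalues satisfy $p^{-1/2}<|\alpha|<p^{1/2}$. The partial $L$-functions $L^\Sigma(z,\phi_i)$ have no zero with $\operatorname{Re}z\geq1$. An isobaric representation is determined by almost all of its local components.
\item[(C)] (\cite[Thm.~1.1]{GJS}.) If the partial standard $L$-function $L^\Sigma(z,\pi)$ has a pole at $z=\frac k2-1$, then for some sign character $\varepsilon$ the global theta lift of $\pi\otimes\varepsilon$ to $\Mp_2$ is non-zero.
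\item[(D)] (\cite{Ku}.) An unramified irreducible quotient of $S(V_p)$ has the Satake eigenvalue $p^{k/2-2}$.
\item[(E)] (\cite[\S6]{CZ2}.) If $\rho$ is irreducible and unitary, then $\Theta_p(\rho)$ is irreducible or zero.\footnote{The hypothesis there is that the exponents $\pm(k/2-1)$ do not occur in the cuspidal support of $\rho$. This holds because unitary $\rho$ have exponents of absolute value at most $1$. The further restriction $\ell\neq-3$, that is $k\neq6$, is used only in Case 2 of that proof. This case needs a Levi factor $GL(2d)$, so it does not occur for $\SL_2$.}
\item[(F)] (\cite{Ra}, \cite[Ch.~3]{MVW}.) The $G_p$-coinvariants of $S(V_p^2)$ are separated by the functionals $\varphi_1\otimes\varphi_2\mapsto\int(\omega(h)\varphi_1)\varphi_2$, for $h\in\Mp_2(\IQ_p)$. This is Rallis' embedding into a degenerate principal series of $\Mp_4$, followed by restriction to the dense orbit of the doubling method.
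\end{enumerate}

\subsection{Local vanishing}

\begin{proposition}\label{local}
Let $\pi_p$ be trivial, or equal to $\Theta_p(\rho)$ with $\rho$ irreducible, unitary and infinite-dimensional. Then
\begin{enumerate}
\item[i)] $H_j(G_p,S(V_p)\otimes\pi_p)=0$ for $j>0$;
\item[ii)] $H_j(G_p,S(V_p)\otimes\pi_p\otimes\det)=0$, unless $k=6$ and $j=2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For trivial $\pi_p$ this follows from \eqref{point} and \eqref{orbit} with $n=1$, since each stabilizer has at least four variables.

We next give a criterion for a smooth module $M$ of $H=\SL_2(\IQ_p)$ to have no higher homology. Suppose that $M$ is separated by functionals $\lambda$ such that
\begin{equation}\label{decay}
\lambda(hm)=O(\|h\|^{-3})\qquad\text{for each }m\in M .
\end{equation}
The action on the tree shows that $H_i(H,M)=0$ for $i\geq2$. It also shows that $H_1(H,M)$ consists of the vectors $m$ fixed by an Iwahori subgroup $\mathcal I$ whose averages over both maximal compact subgroups containing $\mathcal I$ vanish. For $w$ of length $n$ in the affine Weyl group, such a vector satisfies
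\[
m=(-1)^n\sum_{h\in\mathcal Iw\mathcal I/\mathcal I}hm .
\]
The sum has $p^n$ terms, and $\|h\|\asymp p^{n/2}$ in each. Letting $n\to\infty$ in \eqref{decay} gives $\lambda(m)=0$. Hence $H_1(H,M)=0$.

The matrix coefficients of $\omega$ are $O(\|h\|^{-k/2})$, and those of $\rho^\vee$ are bounded. So the criterion applies to $S(V_p)\otimes\rho^\vee$. For $\epsilon\in\{0,1\}$, consider the $H\times G_p$-module $S(V_p^2)\otimes\rho^\vee\otimes\det^\epsilon$, where $H$ acts on the first vector and on $\rho^\vee$. Computing its homology in the two orders gives a spectral sequence
\[
H_i(H,Y_j\otimes\rho^\vee)\ \Longrightarrow\ H_{i+j}(G_p,S(V_p)\otimes\pi_p\otimes{\det}^\epsilon),\qquad Y_j=H_j(G_p,S(V_p^2)\otimes{\det}^\epsilon).
\]

i) Let $\epsilon=0$. Then $Y_j=0$ for $j>0$, by \eqref{point} and \eqref{orbit}. By (F), the criterion applies to $Y_0\otimes\rho^\vee$.

ii) Let $\epsilon=1$. The stabilizer of a pair of vectors has at least $k-4$ variables, with equality only if the pair spans a totally isotropic plane. For $k\geq7$, all the $Y_j$ therefore vanish. For $k=6$, only $Y_1$ can be non-zero, and it is supported at $T=0$. The upper unipotent subgroup of $H$ acts on the stalk at $T$ by an additive character proportional to $T_{11}$. Hence it acts trivially on $Y_1$, and so does its normal closure $H$. Then $H_i(H,Y_1\otimes\rho^\vee)=Y_1\otimes H_i(H,\rho^\vee)$, which vanishes for $i\neq1$.
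\end{proof}

\subsection{Global vanishing}

\begin{proof}[Proof of Theorem \ref{homology} iii) and iv)]
Suppose that $H_*(\pi)\neq0$. By \eqref{kunneth}, $\pi_p^\vee$ is a quotient of $S(V_p)$ for almost all $p$. Irreducible representations of orthogonal groups are self-dual \cite{MVW}, so by (D) the Satake parameter of $\pi_p$ has the eigenvalue $p^{k/2-2}$.

We claim that the sum in (A) contains $1\boxtimes S_d$, with $d=k-3$ or $d=k-1$. By (B), the eigenvalue $p^{k/2-2}$ can only come from a summand with $d_i\geq k-3$. Suppose first that there is only one such summand, and that it has $n_i=1$. Then $\phi_i$ is a character with $\phi_i(p)=1$ for almost all $p$, and $d_i\equiv k-3\bmod2$, as claimed. Otherwise $2(k-3)\leq k$. Then $k=6$, and the sum is $\phi\boxtimes S_3$ with $\phi$ isobaric on $GL(2)$. Almost every $\phi_p$ has the eigenvalue $1$. By (B), $\phi$ is the isobaric sum of $1$ and of its central character, and the claim holds again.

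If $d=k-1$, then almost every $\pi_p$ is trivial. By weak approximation, $\pi$ is trivial on the adelic special orthogonal group, so it is a sign character.

If $d=k-3$, the function $L^\Sigma(z,\pi)$ has the factor $\zeta^\Sigma(z-\frac k2+2)$, which has a pole at $z=\frac k2-1$. The remaining summands have $d_i\leq3$. At this point every other factor is evaluated at an argument at least $1$, so by (B) none of them vanishes. By (C), some twist $\pi\otimes\varepsilon$ has a non-zero theta lift to $\Mp_2$. This lift is cuspidal, since $\pi\otimes\varepsilon$ is orthogonal to the constants. Let $\rho$ be an irreducible summand of it. Each $\rho_p$ is unitary and infinite-dimensional, and by (E) we have $\pi_p\otimes\varepsilon_p\cong\Theta_p(\rho_p)$.

In both cases there is a sign character $\varepsilon=\prod_{v\in T}\det_v$ such that Proposition \ref{local} applies to every $\pi_p\otimes\varepsilon_p$, and such that $\pi_\infty\otimes\varepsilon_\infty$ occurs in $\IC[V]$. The representation $\pi_\infty=\mathcal H_d\otimes\det$ does not occur in $\IC[V]$, because it has no $O(k-1)$-fixed vector. Thus $\infty\in T$, and $T$ contains an odd number $r$ of primes. At these primes we apply Proposition \ref{local} ii), and at the others Proposition \ref{local} i). For $k\geq7$, one factor of \eqref{kunneth} vanishes, which is a contradiction. For $k=6$, the space $H_*(\pi)$ is concentrated in degree $2r\equiv2\bmod4$.
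\end{proof}

\section{Application: mock theta functions beyond theta series}\label{sec_app}

In this section we determine the obstructions in depths two and three, and show that they are realized by mock theta functions.

\begin{proposition}\label{low}
There are exact sequences, graded by the polynomial degree,
\begin{gather*}
0\to\cP_2\to\cA^{\otimes2}\to H_0(R_2)\to0,\\
0\to\cP_3\to(\cP_2\otimes\cA)\cap(\cA\otimes\cP_2)\to H_1(R_3)\to0 .
\end{gather*}
\end{proposition}

\begin{proof}
Filter $\operatorname{Bar}_k$ by the number $m$ of factors. By Proposition \ref{bar}, the elements of $\cA^{\otimes k}$ which survive in the spectral sequence form $\cP_k$, and nothing survives below degree $k$. For $k=2$, this is the first sequence. For $k=3$, Theorem \ref{homology} i) shows that the column $m=2$ of the first page is $(H_0(R_2)\otimes\cA)\oplus(\cA\otimes H_0(R_2))$. So the kernel of the first differential on $\cA^{\otimes3}$ is the stated intersection, and no first differential reaches $H_1(R_3)$. The second differential therefore maps the intersection onto $H_1(R_3)$, with kernel $\cP_3$.
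\end{proof}

\begin{theorem}\label{examples}
The following mock theta functions exist and are transcendental over $\Theta$.
\begin{enumerate}
\item[i)] A function of depth two and weight $1$.
\item[ii)] A function $f$ of depth three and weight $\frac32$, such that $Df\in\cA\otimes\Theta$ and $D^2f\in\cP_2\otimes\Theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first note, following \cite{BF}, that $Lf=h$ has an admissible solution whenever $h$ is admissible. Choose a cusp form $g$ of large weight, vanishing to high order at the cusps, such that $gh$ is real-analytic. Then $gh\,\tau_2^{-2}\,\de\bar\tau$ extends to a $(0,1)$-form of class $C^1$ on a compact modular curve, with values in a line bundle of large degree. The group $H^1$ of this bundle vanishes, so the form has a $\bar\partial$-primitive. This primitive is real-analytic on $\IH$ and bounded at the cusps, and we divide it by $16\pi\I\,g$.

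Consider letters $a=[e;\varphi]$ of polynomial degree zero, and write $t_0[a]=t_0[\varphi]$. Put $f_\emptyset=1$. For words in a basis of these letters, choose admissible solutions of
\[
Lf_{a\otimes w}=t_0[a]\,f_w ,
\]
and extend $w\mapsto f_w$ linearly. Then $Df_{a\otimes w}=a\otimes f_w$. If $w$ has length $k$, the function $f_w\in\cF$ has weight $k/2$, and $D^kf_w=w\otimes1$.

By Theorem \ref{homology} and Proposition \ref{low}, there is such a word in $\cA^{\otimes2}\setminus\cP_2$. There is also one in $(\cP_2\otimes\cA)\cap(\cA\otimes\cP_2)$ which is not in $\cP_3$. In both cases $f_w$ violates condition iii) of Theorem \ref{main}, so it is transcendental over $\Theta$. In the second case, the components of $Df_w$ are of the form $f_{w'}$ with $w'\in\cP_2$, so they lie in $\Theta$ by the same theorem. Finally, $w\in\cP_2\otimes\cA$ gives $D^2f_w\in\cP_2\otimes\Theta$.
\end{proof}

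\begin{remark}
The function in ii) solves an anomaly equation which is unobstructed to order two. Hence the least order which can replace five in Theorem \ref{main} v) is three, four or five. We have not determined which. Nor do we know whether the smallest anomaly equation solved by a theta quotient is always unobstructed: the proof of iv) $\Rightarrow$ v) may produce a larger one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{APS} J.~Adams, D.~Prasad and G.~Savin, \emph{Euler--Poincar\'e characteristic for the oscillator representation}, arXiv:1604.07794.

\bibitem{ABMP} S.~Alexandrov, S.~Banerjee, J.~Manschot and B.~Pioline, \emph{Indefinite theta series and generalized error functions}, Selecta Math. \textbf{24} (2018), arXiv:1606.05495.

\bibitem{AB} S.~Alexandrov and K.~Bendriss, \emph{Mock modularity of Calabi-Yau threefolds}, arXiv:2411.17699.

\bibitem{AFKPS} S.~Alexandrov, S.~Feyzbakhsh, A.~Klemm, B.~Pioline and T.~Schimannek, \emph{Pushing the boundaries: new MSW invariants for compact Calabi-Yau threefolds}, arXiv:2612.02600.

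\bibitem{AP} S.~Alexandrov and B.~Pioline, \emph{Black holes and higher depth mock modular forms}, Comm. Math. Phys. \textbf{374} (2020), arXiv:1808.08479.

\bibitem{Ar} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publ. \textbf{61}, 2013.

\bibitem{BZ} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976).

\bibitem{BKMN} K.~Bringmann, J.~Kaszian, A.~Milas and C.~Nazaroglu, \emph{Higher depth false modular forms}, arXiv:2109.00394.

\bibitem{BN} K.~Bringmann and C.~Nazaroglu, \emph{Depth two mock modularity by Eisenstein series coupling}, arXiv:2607.00643.

\bibitem{BF} J.~H.~Bruinier and J.~Funke, \emph{On two geometric theta lifts}, Duke Math. J. \textbf{125} (2004).

\bibitem{CZ1} R.~Chen and J.~Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.

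\bibitem{CZ2} R.~Chen and J.~Zou, \emph{Big theta equals small theta generically}, arXiv:2309.06343.

\bibitem{Du} J.~L.~Dupont, \emph{Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.

\bibitem{FK} J.~Funke and S.~Kudla, \emph{On some incomplete theta integrals}, Compositio Math. \textbf{155} (2019).

\bibitem{GJS} D.~Ginzburg, D.~Jiang and D.~Soudry, \emph{Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu \textbf{8} (2009), 693--741.

\bibitem{Go} A.~Goncharov, \emph{Volumes of hyperbolic manifolds and mixed Tate motives}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem{GMN} R.~K.~Gupta, S.~Murthy and C.~Nazaroglu, \emph{Squashed toric manifolds and higher depth mock modular forms}, arXiv:1808.00012.

\bibitem{Is} H.~Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups}, arXiv:2301.12143.

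\bibitem{JS} H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta functions of $GL_n$}, Invent. Math. \textbf{38} (1976); \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981).

\bibitem{Ku} S.~Kudla, \emph{On the local theta-correspondence}, Invent. Math. \textbf{83} (1986).

\bibitem{Ma} J.~Manschot, \emph{Vafa--Witten theory and iterated integrals of modular forms}, Comm. Math. Phys. \textbf{371} (2019).

\bibitem{May} J.~P.~May, \emph{Matric Massey products}, J. Algebra \textbf{12} (1969).

\bibitem{MNP} J.~Miller, R.~Nagpal and P.~Patzt, \emph{Stability in the high-dimensional cohomology of congruence subgroups}, Compositio Math. \textbf{156} (2020).

\bibitem{MVW} C.~M{\oe}glin, M.-F.~Vign\'eras and J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. \textbf{1291}, 1987.

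\bibitem{Na} C.~Nazaroglu, \emph{$r$-tuple error functions and indefinite theta series of higher depth}, arXiv:1609.01224.

\bibitem{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. \textbf{14} (1980).

\bibitem{Ra} S.~Rallis, \emph{On the Howe duality conjecture}, Compositio Math. \textbf{51} (1984).

\bibitem{Vi} M.-F.~Vign\'eras, \emph{S\'eries th\^eta des formes quadratiques ind\'efinies}, Lecture Notes in Math. \textbf{627} (1977).

\bibitem{WR} M.~Westerholt-Raum, \emph{Indefinite theta series on cones}, arXiv:1608.08874.

\bibitem{Za} D.~Zagier, \emph{Ramanujan's mock theta functions and their applications}, Ast\'erisque \textbf{326} (2009).

\bibitem{Zw} S.~Zwegers, \emph{Mock theta functions}, thesis, Utrecht, 2002, arXiv:0807.4834.

\end{thebibliography}

\end{document}
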